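\documentclass[onecolumn,amsmath,amssymb]{revtex4}

\begin{document}

\title{Simulating lattice gauge theories on a quantum computer at arbitrarily weak coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the cost of real-time evolution of the U(1) and SU($N$) Kogut--Susskind Hamiltonians on a universal quantum computer. For $M$ lattice sites, spacing $a$, coupling $g$ and time $t_{\rm phys}$, the best existing algorithms use $Mt_{\rm phys}/(ag^2)$ operations, up to logarithms. We show that $Mt_{\rm phys}/a$ operations suffice, up to a factor polylogarithmic in the volume, the time, $1/g$ and the inverse error. The dependence on the coupling is thereby improved exponentially. The bound holds for every state whose energy per site is at most of the order of the largest magnetic energy of a plaquette, and it extends to staggered fermions. The error is measured in norm against the untruncated theory. For low-lying states of the pure gauge theory only nearest-neighbor gates are needed. The proof combines a coupling-independent light cone for non-Abelian gauge fields, a circuit that follows classical trajectories in superposition, and a coherent method of assigning work to the regions of large electric flux.
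\end{abstract}

\maketitle

\section{\label{sec:intro}Introduction}

Real-time dynamics is among the parts of gauge theory least accessible to classical computation. Euclidean Monte Carlo methods do not give it directly, and tensor network methods are limited by the growth of entanglement. A quantum computer has neither limitation, and it is natural to ask how many operations it needs.

Byrnes and Yamamoto \cite{BY} gave the first answer for the U(1), SU(2) and SU(3) Hamiltonians of Kogut and Susskind \cite{KS}. They stored each link in registers labeled by representations of the group. For $M$ sites, they found that the number of qubits is linear in $M$, and that the cost of a Trotter step is between linear and quadratic in $M$. Error bounds and better circuits for product formulas followed \cite{Shaw,KanNam,DSS}. Tong {\it et al.} \cite{Tong} controlled the truncation of the electric field rigorously. Using the block decomposition of Haah {\it et al.} \cite{HHKL} and the interaction picture \cite{LW}, they reached a cost that is linear in volume and time up to logarithms, and polylogarithmic in the inverse error. Rhodes {\it et al.} \cite{Rhodes} worked out this algorithm for groups up to SU(3), and Schmidhuber and Harrow \cite{SH} recently did so for all SU($N$).

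One parameter still enters these results as a power. The algorithms of Refs.~\cite{Tong,Rhodes,SH} expand in the magnetic term and pay for its norm, which is of order $1/(ag^2)$ per plaquette. Evolution for a time $t_{\rm phys}$ therefore takes $Mt_{\rm phys}/(ag^2)$ operations, up to logarithms. Better cutoffs at weak coupling have been found for U(1) \cite{FT,LQ}, but the cutoff enters this count only through a logarithm. Weak coupling is the regime of the continuum limit, and the speed of light does not grow there. One may therefore suspect that the factor $1/g^2$ is unnecessary.

In this paper we remove it. As in Ref.~\cite{BY}, we write the physical Hamiltonian as $(g^2/2a)H$. Here $H$ is the sum of the electric term $K$ and a nonnegative magnetic term of strength $x=2/g^4$, and is defined in Eq.~(\ref{ham}). The operator $e^{-iHT}$ corresponds to
\begin{equation}
\sqrt{x}\,T=\frac{t_{\rm phys}}{\sqrt2\,a},\qquad xT=\frac{t_{\rm phys}}{ag^2}.
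\end{equation}
Fix the dimension $d\ge2$ and the group $G={\rm U}(1)$ or ${\rm SU}(N)$. Let $x\ge1$, $w\ge1$, $T>0$ and $0<\epsilon<1/2$, and put ${\cal L}=\log[wxM(2+T)/\epsilon]$. We prove the following two statements.

{\it (a) There is a circuit of
\begin{equation}
\sqrt{w}\,M\,(1+\sqrt{x}\,T)\,{\cal L}^{O(1)}
\label{main}
\end{equation}
one- and two-qubit gates, on $O(M{\cal L})+{\cal L}^{O(1)}$ qubits, that applies $e^{-iHT}$ with norm error at most $\epsilon$ to every state in the spectral subspace $K\le wxM$ and to every state in the spectral subspace $H\le wxM$.}

{\it (b) Let $E_0$ be the ground state energy. On the spectral subspace $H\le E_0+wx$, the same accuracy is reached by a nearest-neighbor circuit of depth $\sqrt w\,(1+\sqrt x\,T){\cal L}^{O(1)}$ on a $d$-dimensional array of $M{\cal L}^{O(1)}$ qubits.}

Thus $xT$ is replaced by $\sqrt x\,T$. The hypothesis of (a) is mild, since the magnetic term never exceeds $O(xM)$. With $w=O(1)$ it covers the strong coupling vacuum, the interacting vacuum, and all states with an electric flux of order $1/g^2$ on every link.

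Three choices should be noted. First, we keep the electric basis of Ref.~\cite{BY}, with the labels written in binary. Second, for SU($N$) we use two single-link circuits from Ref.~\cite{SH}, which are stated in Sec.~\ref{sec:ops}. For U(1) the ordinary quantum Fourier transform is enough. Third, we regard $d$ and $N$ as constants and do not optimize the power of ${\cal L}$.

The argument has three ingredients. The first is a Lieb--Robinson bound with velocity $O(\sqrt x)$ instead of $O(x)$. Such a velocity is known for Abelian rotors \cite{Hamma,WH}, and we obtain it for non-Abelian links with no cutoff. The second is a circuit that evolves a small block of links at a cost set by its classical frequencies instead of its energies. Weak coupling is a semiclassical limit, a fact used in Ref.~\cite{FT} to bound the cutoff. Expansions about classical trajectories and superpositions of wave packets are old tools in this limit \cite{Hepp,HK,LL}. In quantum algorithms based on product formulas of fixed order, however, the cost of an accurate wavefunction grows as a power of $1/\hbar$ \cite{JLL}, and bounds uniform in $\hbar$ concern smooth observables \cite{BF}. Our circuit is polylogarithmic in both $1/\hbar$ and $1/\epsilon$. The third ingredient deals with the possibility that energy collects in a few blocks, whose positions are in superposition.

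We fix notation and the basic circuits in Sec.~\ref{sec:prelim}. Sec.~\ref{sec:divide} divides the lattice into blocks, Sec.~\ref{sec:block} evolves one block, and Sec.~\ref{sec:whole} proves (a) and (b) and adds fermions. Initial states and measurements are the subject of Sec.~\ref{sec:init}, and Sec.~\ref{sec:conc} contains our conclusions. Two calculations are placed in appendices.

\section{\label{sec:prelim}Preliminaries}

\subsection{\label{sec:lgt}Lattice gauge theory}

Take a rectangular lattice with $M$ sites, sides of length at least three, and open or periodic boundaries. Each link $l$ carries the space $L^2(G)$. On it act the matrix $U_l$, by multiplication, and the electric fields $E^\alpha_l$, defined by $(e^{i\theta\cdot E}\psi)(U)=\psi(e^{-i\theta\cdot\tau}U)$. The generators obey ${\rm Tr}\,\tau^\alpha\tau^\beta=\frac12\delta^{\alpha\beta}$. For U(1) we set $N=1$ and $\tau=1$. Then
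\begin{equation}
[E^\alpha,U]=-\tau^\alpha U,\qquad [E^\alpha,E^\beta]=if^{\alpha\beta\gamma}E^\gamma,\qquad \sum_\alpha\tau^\alpha\tau^\alpha=C_F ,
\label{comm}
\end{equation}
with $C_F$ a number. Let $Z(p)={\rm Tr}\,U_1U_2U_3^\dagger U_4^\dagger$ be the trace around the plaquette $p$. For any set ${\cal P}$ of plaquettes define
\begin{equation}
H_{\cal P}=K+x\sum_{p\in{\cal P}}v_p,\qquad K=\sum_{l,\alpha}(E_l^\alpha)^2,\qquad v_p=2N-Z(p)-Z^\dagger(p).
\label{ham}
\end{equation}
We have $0\le v_p\le4N$. The Hamiltonian $H$ contains all plaquettes. The fields and the operators $e^{-iH_{\cal P}t}$ preserve smooth wavefunctions, and identities between unbounded operators are understood on these. We never use Gauss's law, so no charge sector is excluded.

For a set $S$ of links, $K_S$ is the part of $K$ on $S$, and $\Pi_S(\Lambda)$ is the projector onto $K_S\le\Lambda^2$. We omit $S$ when it contains all the links under discussion. The letter $C$ denotes constants that depend only on $d$ and $N$ and may change from line to line.

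A link is stored as $|\lambda,m_L,m_R\rangle$, where $\lambda$ is a highest weight and $m_L,m_R$ are Gelfand--Tsetlin patterns. A cutoff $B$ on $\lambda$ requires $O(\log B)$ qubits, and $K_S$ is an explicit quadratic function of the labels. We say that a circuit applies an operator ${\cal U}$ with error $\eta$ on a subspace if it takes $\psi\otimes|0\rangle$ to within $\eta$ of ${\cal U}\psi\otimes|0\rangle$ for all unit vectors $\psi$ in that subspace. Here $|0\rangle$ is the state of the ancillas. A state specified by its energy is supplied through its projection onto the registers, and the resulting error is included in $\epsilon$.

\subsection{\label{sec:ops}Operations on the link registers}

A circuit block encodes a contraction $A$ if $A$ is its matrix element between the states $|0\rangle$ of some ancillas. Block encodings can be multiplied and combined convexly, and their errors add. We also use oblivious amplitude amplification \cite{Berry,GSLW} in the following form. Suppose that a block encoding is within $\eta$ of $\alpha\,{\cal U}\Pi$, where ${\cal U}$ is unitary, $\Pi$ is an efficiently computable projector, and $\alpha\ge1/5$ is known. Lowering $\alpha$ to $\sin(\pi/18)$ and performing four rounds of amplification gives a circuit that applies ${\cal U}$ with error $O(\sqrt\eta)$ on the range of $\Pi$.

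We need two operations on a link with cutoff $B$. For SU($N$), each can be performed with error $\eta$ using ${\rm poly}(\log B,\log\eta^{-1})$ gates \cite{SH}.

(F1) The Fourier transform $\psi\mapsto\sum_u\sqrt{\omega_u}\,\psi(U_u)|u\rangle$ (Theorem 4.8 of Ref.~\cite{SH}). The points $U_u\in G$ and weights $\omega_u$ form a grid for which this map is an exact isometry below the cutoff. The entries of $U_u$ can be computed from $u$ within the same cost.

(F2) The action of a fixed element of $G$ in the representation $\lambda$ held in the register (Theorem 3.1 and Corollary 5.4 of Ref.~\cite{SH}).

The transform for SU(2) was obtained independently in Ref.~\cite{Prakash}. For U(1), these operations are the cyclic Fourier transform and a phase.

They will be used in only one way. Let $q$ be a size parameter. Let $O$ be one of the $E_l^\alpha$, or the real or imaginary part of an entry of $U_l$. Let $F(u)$ be a contraction between ancilla spaces that depends on a real number $u$, with Lipschitz constant at most $2^{{\rm poly}(q)}$. Suppose that $F(u)$ can be block encoded with error $2^{-q}$ by ${\rm poly}(q)$ gates, given $u$ in binary. We then call $F(O)$ {\it elementary}. Operations on the ancillas alone are a special case. Appendix~\ref{app:reg} shows that a product of ${\rm poly}(q)$ elementary operators, applied after $\Pi(\Lambda)$ with $\Lambda\le2^q$, can be block encoded with ${\rm poly}(q)$ gates and error ${\rm poly}(q)2^{-q}$.

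\section{\label{sec:divide}Dividing the lattice into blocks}

\subsection{\label{sec:flux}Bounds on the electric flux}

We first need bounds on the flux that hold for all times. The argument is of the kind used in Refs.~\cite{AKL,Tong,FT,LQ}. For low-lying states of U(1), Ref.~\cite{FT} gives a sharper bound than we require.

An entry of $U_l$ or $U_l^\dagger$ takes the representation $\lambda$ into the constituents $\lambda'$ of its product with the fundamental representation or its conjugate. Generators add in a product. By the triangle inequality, the square roots of the Casimir eigenvalues of $\lambda$ and $\lambda'$ differ by at most $\sqrt{C_F}$. A plaquette has four links, so any sum of plaquette terms changes $\sqrt{K_S}$ by at most $b=2\sqrt{C_F}$.

Consider any Hamiltonian (\ref{ham}) on $n$ links, with ground state energy $E_0\ge0$. Write it as $K_S+V_S+H'$, where $V_S$ contains the plaquettes that meet $S$. Then $0\le V_S\le\nu$ with $\nu=Cx|S|$. Let $E'$ be the lowest eigenvalue of $H'$. A ground state of $H'$ that is constant on $S$ shows that $E_0\le E'+\nu$. If $P$ projects onto $H_{\cal P}\le E_0+{\cal E}$, it follows that $0\le(H_{\cal P}-E')P\le{\cal E}+\nu$.

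Put $Q_\Lambda=1-\Pi_S(\Lambda)$. This commutes with $K_S+H'-E'$, which is at least $\Lambda^2$ on its range. From
\begin{equation}
(K_S+H'-E')Q_\Lambda P=Q_\Lambda P(H_{\cal P}-E')P-Q_\Lambda V_SQ_{\Lambda-b}P
\end{equation}
we obtain $(\Lambda^2-{\cal E}-\nu)\|Q_\Lambda P\|\le\nu\|Q_{\Lambda-b}P\|$. Once $\Lambda^2\ge{\cal E}+3\nu$, each step of size $b$ thus gains a factor of two. For every integer $k\ge1$,
\begin{equation}
\|[1-\Pi_S(\Lambda)]P\|\le2^{-k}\quad\mbox{if}\quad\Lambda^2\ge C({\cal E}+x|S|+k^2).
\label{flux1}
\end{equation}

Now let $S$ contain all $n$ links. We have $\|H_{\cal P}^k\Pi(\Lambda)\|\le[(\Lambda+bk)^2+\nu]^k$. A unit vector in the range of $\Pi(\Lambda)$ therefore has a component of norm at most $2^{-k}$ above the energy ${\cal E}=2[(\Lambda+bk)^2+\nu]$. The rest of the vector obeys (\ref{flux1}) at all times. For every real $t$ we conclude that
\begin{equation}
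\|[1-\Pi(\Lambda')]e^{-iH_{\cal P}t}\Pi(\Lambda)\|\le2^{1-k}\quad\mbox{if}\quad\Lambda'^2\ge C(\Lambda^2+xn+k^2).
\label{flux2}
\end{equation}

\subsection{\label{sec:cone}Speed of propagation}

Call two links adjacent if they lie in a common plaquette. Let $B$ be a bounded Hermitian operator on a set $S$ of links that preserves smooth wavefunctions. Operators evolve in the Heisenberg picture of any $H_{\cal P}$. We regard $U_l$ and ${\sf E}_l=\sum_\alpha\tau^\alpha E^\alpha_l$ as operators on the tensor product of $\mathbb{C}^N$ with the Hilbert space. There $U_l$ is unitary and ${\sf E}_l$ is symmetric. Eq.~(\ref{comm}) gives $\dot U_l=-i(2{\sf E}_l+C_F)U_l$, so that $\Gamma_l(t)=[U_l(t),B]$ obeys
\begin{equation}
\dot\Gamma_l=-i\,[2{\sf E}_l(t)+C_F]\,\Gamma_l-2i\,[{\sf E}_l(t),B]\,U_l(t).
\end{equation}
The first term is unbounded, but it does not contribute to the derivative of $\|\Gamma_l\phi\|^2$ for any smooth $\phi$. For $l\notin S$ we have $\Gamma_l(0)=0$, and hence for $t\ge0$
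\begin{equation}
\|\Gamma_l(t)\|\le2\int_0^tds\,\|[{\sf E}_l(s),B]\| .
\end{equation}

The commutator on the right also vanishes at $s=0$. Moreover, $\dot{\sf E}_l$ is $x$ times a polynomial of bounded size in the entries of $U_{l'}$ and $U_{l'}^\dagger$, where $l'$ is equal or adjacent to $l$. Since $B$ is Hermitian, the commutator of any such entry with $B$ has norm at most $\|\Gamma_{l'}\|$. Let $u_k(t)$ be the largest $\|\Gamma_l(t)\|$ among links at distance at least $k$ from $S$. The Leibniz rule gives, for $k\ge1$ and a constant $c_0\ge1$,
\begin{equation}
u_k(t)\le c_0^2\,x\int_0^tds\int_0^sds'\,u_{k-1}(s').
\label{second}
\end{equation}
Negative times are treated in the same way. Iterating from $u_0\le2\|B\|$, we find
\begin{equation}
u_k(t)\le2\|B\|\,\frac{(c_0\sqrt x\,|t|)^{2k}}{(2k)!}.
\label{cone}
\end{equation}
The velocity is $O(\sqrt x)$ because each factor of $x$ comes with two time integrals. In physical units it is independent of $g$ and $a$. No assumption on the state has been made.

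\subsection{\label{sec:layers}Decomposition of the time evolution}

We now insert (\ref{cone}) into the construction of Ref.~\cite{HHKL}. Let $|t|\le t_0=1/(c_0\sqrt x)$ and let $\ell$ be a positive integer. Locate each plaquette by its lowest corner. The coordinates of two plaquettes that share a link then differ by at most one.

Along one direction, choose cuts that are at least $4\ell$ apart and leave no uncut stretch longer than $8\ell$. Let ${\cal X}\subset{\cal P}$ contain the plaquettes located on a cut, and let ${\cal Y}\subset{\cal P}$ contain those within $\ell$ of a cut. The unitaries $e^{iH_{{\cal P}\setminus{\cal X}}t}e^{-iH_{\cal P}t}$ and $e^{iH_{{\cal Y}\setminus{\cal X}}t}e^{-iH_{\cal Y}t}$ are both generated by $x\sum_{p\in{\cal X}}v_p$, in the interaction pictures of $H_{{\cal P}\setminus{\cal X}}$ and $H_{{\cal Y}\setminus{\cal X}}$ respectively. Two applications of Duhamel's formula give
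\begin{equation}
\left\|e^{-iH_{\cal P}t}-e^{-iH_{{\cal P}\setminus{\cal X}}t}\,e^{iH_{{\cal Y}\setminus{\cal X}}t}\,e^{-iH_{\cal Y}t}\right\|
\le x^2t^2\sum_{p\in{\cal X}}\sum_{p'\in{\cal P}\setminus{\cal Y}}\max_{|s|\le|t|}\|[v_p(s),v_{p'}]\|\le\frac{CxM^2}{(2\ell)!}.
\end{equation}
Here $v_p(s)$ evolves with $H_{{\cal Y}\setminus{\cal X}}$. The last step uses (\ref{cone}) with $B=v_{p'}$, whose links are at distance at least $\ell$ from those of $p$.

Each of the three factors has the form (\ref{ham}), so we may repeat the construction in the remaining directions. With $\ell=O(\log(xM/\eta))$, the operator $e^{-iHt}$ is then within $\eta$ of a product of at most $3^d$ {\it layers} $e^{\pm iH_{\cal P}t}$. In each layer the plaquettes fill boxes of side $O(\ell)$, and different boxes have no link in common. We call the links of one box a {\it block}, and count each remaining link as a block of its own. A layer is a tensor product of evolutions of at most $dM$ blocks with $O(\ell^d)$ links each. Up to translation there are $O(\ell^d)$ shapes of block.

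\section{\label{sec:block}Evolving a block along classical trajectories}

An expansion in the magnetic term would need of order $xt_0\sim\sqrt x$ steps to evolve a block for the time $t_0$. We instead record the approximate values of all fields in an ancilla, evolve relative to the classical trajectory starting at the recorded point, and erase the record.

\subsection{\label{sec:scale}Rescaled Hamiltonian}

Let the block have $n$ links and Hamiltonian $H_{\cal P}$, and let $\Lambda\ge\sqrt x$. Let $O_1,\dots,O_m$ be a list of the operators $E_l^\alpha/\Lambda$ and of the real and imaginary parts of the entries of the $U_l$, so that $m=O(n)$. By (\ref{comm}) they close under commutation with real coefficients:
\begin{equation}
[O_j,O_k]=\frac{i}{\Lambda}\sum_{j'} c_{jk}^{j'}O_{j'},\qquad\sum_{k,j'}|c_{jk}^{j'}|\le C,\qquad H_{\cal P}=\Lambda^2h(O).
\label{alg}
\end{equation}
The real polynomial $h$ has degree at most four. Apart from its constant term, its coefficients are bounded by $C$, because $x\le\Lambda^2$. Each variable occurs in at most $C$ monomials, and the operators within one monomial commute. Thus $1/\Lambda$ plays the part of $\hbar$. For $z\in\mathbb{R}^m$ we write $|z|=\max_j|z_j|$, and we use the induced norm for $m\times m$ matrices.

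Let $q$ be a multiple of four, and set
\begin{equation}
\rho=\frac{C_1q}{\sqrt\Lambda},\qquad\Delta=\frac{\rho}{2q},\qquad D=17m\rho,\qquad r_*=18m\rho,\qquad\beta=C_2m^3q^2 .
\label{param}
\end{equation}
For the moment we assume that
\begin{equation}
q\ge C_3m\log\Lambda,\qquad\Lambda\ge C_3m^2q^2 .
\label{assume}
\end{equation}
The constants $C_1,C_2,C_3$ are chosen sufficiently large, in this order. In particular $r_*\le1/4$. Our first aim is to apply the single step
\begin{equation}
{\cal U}=e^{-i\Lambda\delta\,h(O)}=e^{-iH_{\cal P}\delta/\Lambda},\qquad0<\delta\le1/\beta,
\end{equation}
to a unit vector $\psi$ in the range of $\Pi(\Lambda)$. Backward evolution is obtained by changing the sign of $h$. Throughout this section, $\approx$ means equality up to a norm error $\Lambda^{Cm}2^{-q}$, with $C$ independent of $C_3$.

\subsection{\label{sec:locate}Locating the state in phase space}

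Define the window
\begin{equation}
\sigma(u)=\left[\frac{\sin(u/\rho)}{u/\rho}\right]^{2q}.
\end{equation}
Its Fourier transform is supported in $[-1/\Delta,1/\Delta]$. By Poisson summation, ${\cal N}=\sum_{y\in\Delta\mathbb{Z}}\sigma(u-y)^2$ does not depend on $u$, and ${\cal N}\ge1$. For a label $y$ in the grid $(\Delta\mathbb{Z})^m$ put
\begin{equation}
S_y={\cal N}^{-m/2}\sigma(O_m-y_m)\cdots\sigma(O_1-y_1),\qquad J=\sum_y|y\rangle\otimes S_y,\qquad P(Y)=\sum_{y\in Y}S_y^\dagger S_y .
\end{equation}
Summing over $y_m$, then $y_{m-1}$, and so on shows that $J$ is an isometry. Hence $0\le P(Y)\le1$ for every set $Y$ of labels.

We measure localization about a point $z$ by moments. With $\xi_j=O_j-z_j$, let
\begin{equation}
\|\phi\|^{(k)}_{z,r}=\max_{0\le p\le k}\ \max_{j_1,\dots,j_p}\ r^{-p}\,\|\xi_{j_1}\cdots\xi_{j_p}\phi\| .
\label{moment}
\end{equation}
This decreases with $r$, and expanding the products shows that
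\begin{equation}
\|\phi\|^{(k)}_{z',\,r+|z-z'|}\le\|\phi\|^{(k)}_{z,r}.
\label{shift}
\end{equation}
Appendix~\ref{app:moments} proves two properties of $J$. The first is that it localizes: for $|y|\le10$,
\begin{equation}
\|S_y^\dagger S_y\phi\|^{(2q)}_{y,\rho}\le8^m\|\phi\|^{(2q)}_{y,10}.
\label{localize}
\end{equation}
The second is that it finds a localized state. If $|z|\le10$, $\rho\le r\le10$, and $Y$ contains all labels with $|y-z|\le4r$, then
\begin{equation}
\|[1-P(Y)]\phi\|\le\Lambda^{Cm}2^{-q}\|\phi\|^{(q)}_{z,r}.
\label{find}
\end{equation}

Each $O_j$ raises $\sqrt K$ by at most $b$, and $2qb\le\Lambda$. On the range of $\Pi(2\Lambda)$ each $O_j$ has norm at most two. Therefore $\|\psi\|^{(2q)}_{0,2}\le1$. Let $Y_0$ be the set of labels with $|y|\le8$, of which there are at most $\Lambda^m$. Eqs.~(\ref{shift})--(\ref{find}) now give a decomposition into wave packets,
\begin{equation}
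\psi\approx\sum_{y\in Y_0}\phi_y,\qquad\phi_y=S_y^\dagger S_y\psi,\qquad\|\phi_y\|^{(2q)}_{y,\rho}\le8^m .
\label{packets}
\end{equation}

\subsection{\label{sec:packet}Evolution of a localized state}

The classical equations of motion, and an associated matrix ${\sf A}(s)$, are defined by
\begin{equation}
\dot z={\sf M}(z)z,\qquad\dot{\sf A}={\sf M}(z(s)){\sf A},\qquad{\sf A}(0)=1,\qquad{\sf M}(z)_{kj'}=-\sum_j\partial_jh(z)\,c_{jk}^{j'} .
\label{flow}
\end{equation}
Note that $z(s)={\sf A}(s)z$, where $z=z(0)$. On the cube $|z|\le12$, the norm and the Lipschitz constant of ${\sf M}$ are bounded independently of $m$. Since $\delta$ is small, trajectories that start in $|z|\le10$ move by at most one for $|s|\le\delta$, and satisfy $\|{\sf A}(s)\|\le2$. Let $\Phi$ and $\Phi^{-1}$ be the flows for the times $\delta$ and $-\delta$. Both have Lipschitz constant at most two on $|z|\le10$.

Fix $|z|\le9$. Let $R(s)$ be the propagator of the Hamiltonian linearized about the trajectory:
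\begin{equation}
i\dot R=\Lambda h^{\rm lin}_sR,\qquad h^{\rm lin}_s=h(z(s))+\sum_j\partial_jh(z(s))\,[O_j-z_j(s)],\qquad R(0)=1 .
\label{lin}
\end{equation}
Its explicit form is given in Sec.~\ref{sec:eff}. By (\ref{alg}), the operators $R^\dagger O_kR$ obey the same linear equation as ${\sf A}$. It follows that
\begin{equation}
R^\dagger(s)\,[O-z(s)]\,R(s)={\sf A}(s)\,\xi,\qquad\xi=O-z .
\label{transport}
\end{equation}

In the interaction picture of $R$, the Hamiltonian is $W(s)=\Lambda R^\dagger[h(O)-h_s^{\rm lin}]R$. The difference in brackets consists of $O(m)$ monomials of degrees two to four in $O-z(s)$, with bounded coefficients. By (\ref{transport}), $W(s)$ is a polynomial in the noncommuting variables $\xi_j$. Define the {\it size} of such a polynomial as the sum of the absolute values of its coefficients, a term of degree $p$ being weighted by $(2r_*)^p$. The size of a product is at most the product of the sizes. Since $\|{\sf A}\|\le2$ and $4r_*\le1$, the size of $W(s)$ is at most
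\begin{equation}
C\Lambda m(4r_*)^2\le\beta .
\end{equation}
The factor $\Lambda$ has cancelled. This is the source of the speedup.

Let $\Theta_z$ be the truncated Dyson series
\begin{equation}
\Theta_z(\xi)=\sum_{k<q/4}(-i)^k\int_{0\le s_1\le\dots\le s_k\le\delta}W(s_k)\cdots W(s_1)\,d^ks .
\label{dyson}
\end{equation}
It has degree less than $q$ and size at most $e^{\beta\delta}\le e$. Suppose that $\|\phi\|_{z,r}^{(2q)}\le1$ for some $r\le r_*$. By Duhamel's formula, the remainder of the series is an ordered integral of a unitary times $q/4$ factors of $W$ acting on $\phi$. Therefore
\begin{equation}
\|{\cal U}\phi-R(\delta)\Theta_z(\xi)\phi\|\le\frac{(\beta\delta)^{q/4}}{(q/4)!}\le2^{-q}.
\label{remainder}
\end{equation}
A product of at most $q$ factors $O_j-\Phi(z)_j$ can be moved through $R(\delta)$ by (\ref{transport}). Together with $\Theta_z$ it gives a polynomial of degree at most $2q$ in $\xi$. Hence
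\begin{equation}
\|R(\delta)\Theta_z(\xi)\phi\|^{(q)}_{\Phi(z),\,2r}\le e .
\label{stays}
\end{equation}
The state thus stays localized about the classical trajectory.

For the circuit we need bounded operators. Let $\tilde\xi_j$ be $\xi_j$ with its spectrum clipped to $[-2r_*,2r_*]$, and define
\begin{equation}
\tilde{\cal U}_z=R(\delta)\,\Theta_z(\tilde\xi),\qquad\|\tilde{\cal U}_z\|\le e .
\end{equation}
We have $|\xi_j-\tilde\xi_j|\le|\xi_j|^{q+1}/(2r_*)^q$. In a monomial of degree $p\le q$ acting on $\phi$, replace the factors one at a time, starting from the left. Each replacement changes the result by at most $(2r_*)^p2^{-q}$. Combining this with (\ref{remainder}), we obtain for every $\phi$
\begin{equation}
\|(\tilde{\cal U}_z-{\cal U})\phi\|\le(1+eq)\,2^{-q}\,\|\phi\|^{(2q)}_{z,r_*}.
\label{local}
\end{equation}

\subsection{\label{sec:erase}Erasing the label}

If we applied $J$ and then $\tilde{\cal U}_y$, the label $y$ would remain entangled with the fields. A second measurement determines $y$ only to within its own resolution. Erasing $y$ directly could then lose a constant factor in amplitude for each of the $m$ coordinates. We avoid this by keeping only a much coarser label $z$, spread uniformly over a large box around $y$. Erasure by reversing the preparation of a smeared copy also appears in the resampling method of Kitaev and Webb \cite{KW}.

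Let $Y_1$ be the set of labels with $|y'|\le10$. For $y'\in Y_1$, let $\gamma(y')$ be a computed grid point within $\Delta$ of $\Phi^{-1}(y')$. For grid points $z$ define
\begin{equation}
A_z=P\big(\{y\in Y_0:|z-y|\le D\}\big),\qquad B_z=P\big(\{y'\in Y_1:|z-\gamma(y')|\le D+17\rho\}\big).
\end{equation}
Let $n_A$ and $n_B$ be the numbers of grid points with $|z|\le D$ and $|z|\le D+17\rho$. Both bounds are multiples of $\Delta$, so
\begin{equation}
n_B/n_A\le(1+1/m)^m\le e .
\label{ratio}
\end{equation}
The operators
\begin{equation}
V_A=n_A^{-1/2}\sum_z|z\rangle\otimes A_z,\qquad V_B=n_B^{-1/2}\sum_z|z\rangle\otimes B_z
\end{equation}
are contractions. Indeed, to obtain $V_A$ we apply $J$, project onto $y\in Y_0$, prepare the uniform superposition of the $n_A$ points $z$ around $y$, and apply $J^\dagger$. For $V_B$ we use $Y_1$ and the $n_B$ points around $\gamma(y')$. Now consider
\begin{equation}
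{\cal A}=V_B^\dagger\Big[\sum_{|z|\le9}|z\rangle\langle z|\otimes\frac{\tilde{\cal U}_z}{e}\Big]V_A\,\Pi(\Lambda),\qquad
{\cal A}\psi=\frac{1}{e\sqrt{n_An_B}}\sum_{y\in Y_0}\ \sum_{|z-y|\le D}B_z\,\tilde{\cal U}_z\,\phi_y .
\label{A}
\end{equation}

Take one term of this sum. Since $D+\rho\le r_*$, Eqs.~(\ref{shift}), (\ref{packets}) and (\ref{local}) give $\tilde{\cal U}_z\phi_y\approx{\cal U}\phi_y$. Next apply (\ref{remainder}) and (\ref{stays}) with the center $y$ and $r=\rho$. They show that ${\cal U}\phi_y\approx\chi$ for a vector with $\|\chi\|^{(q)}_{\Phi(y),2\rho}\le e\,8^m$. Every label with $|y'-\Phi(y)|\le8\rho$ lies in $Y_1$ and satisfies
\begin{equation}
|\gamma(y')-y|\le16\rho+\Delta\le17\rho .
\end{equation}
It therefore belongs to the set that defines $B_z$, and (\ref{find}) gives $B_z\chi\approx\chi$. Altogether $B_z\tilde{\cal U}_z\phi_y\approx{\cal U}\phi_y$, independently of $z$.

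The sum over $z$ now gives a factor $n_A$. The sum over $y$ multiplies the error by at most $\Lambda^m$, and by (\ref{packets}) it reassembles $\psi$. Using (\ref{ratio}), we arrive at
\begin{equation}
{\cal A}\approx\alpha\,{\cal U}\,\Pi(\Lambda),\qquad\alpha=\frac1e\sqrt{\frac{n_A}{n_B}}\ge e^{-3/2}>\frac15 .
\label{step}
\end{equation}
The number $\alpha$ is known and does not depend on the state.

\subsection{\label{sec:eff}Efficiency of the block evolution}

We next check that ${\cal A}$ is built from ${\rm poly}(q)$ elementary operators. Recall that $m\le q$ and $\Lambda\le2^q$.

Only the part of $J$ with $y\in Y_1$ is needed. It is a product of $m$ operators $F(O_j)$ with $F(u)={\cal N}^{-1/2}\sum_{|y|\le10}\sigma(u-y)|y\rangle$. By (\ref{tail}) below, all but $2^{-q}$ of this vector lies on the $O(q)$ labels with $|y-u|\le2\rho$. These amplitudes can be computed and loaded one by one.

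The linear Hamiltonian in (\ref{lin}) is a number plus a sum over links of terms $\zeta(s)\cdot E+\Lambda\,{\rm Re}\,{\rm Tr}[\Xi(s)U]$, with bounded coefficients $\zeta$ and $\Xi$. Let ${\sf L}(k)$ be left translation by $k\in G$, so that ${\sf L}(e^{i\theta\cdot\tau})=e^{i\theta\cdot E}$ and ${\sf L}^\dagger(k)U{\sf L}(k)=kU$. Differentiation shows that the propagator of one such term is
\begin{equation}
{\sf L}(k(s))\,\exp\Big(-i\Lambda\int_0^s{\rm Re}\,{\rm Tr}[\Xi(s')k(s')U]\,ds'\Big),\qquad i\dot k=(\zeta\cdot\tau)k,\quad k(0)=1 .
\end{equation}
Since $k(\delta)$ is close to the identity, it is a product $\prod_\alpha e^{i\theta_\alpha\tau^\alpha}$, whose angles can be found by Newton's method. Thus $R(\delta)$ is a phase, which we retain, times $m$ factors $e^{i\theta_jO_j}$.

All these coefficients, as well as ${\sf A}(s)$ and $\Phi^{-1}$, come from the polynomial differential equation (\ref{flow}) and linear equations driven by it. The bounds on the right-hand sides also hold for complex arguments. The solutions are therefore analytic in a disk $|s|\le1/C$, whose radius exceeds $2\delta$. Their Taylor series give ${\rm poly}(q)$ bits with ${\rm poly}(q)$ reversible operations, controlled on the label register.

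Finally, $W(s)/\beta$ with clipped variables is a combination of $O(m^4)$ products of the elementary contractions $\tilde\xi_j/(2r_*)$, with coefficients of total absolute value at most one. The $k$th term of (\ref{dyson}) is $(\beta\delta)^k/k!$ times an average of products of these over sorted times. Discretizing the times with ${\rm poly}(q)$ bits gives the usual block encoding of $\Theta_z(\tilde\xi)/e$ \cite{LW,KSB}.

By Sec.~\ref{sec:ops}, we can now block encode ${\cal A}$ with ${\rm poly}(q)$ gates. By (\ref{assume}) and (\ref{step}), the result is within $2^{-2q/3}$ of $\alpha\,{\cal U}\Pi(\Lambda)$. Amplitude amplification then applies ${\cal U}$ with error $2^{-q/4}$ on the range of $\Pi(\Lambda)$.

It remains to remove the assumptions (\ref{assume}) and to repeat the step. Given $\Lambda\ge\sqrt x$, $|t|\le1$ and $0<\eta<1/2$, put $\Lambda'=Cm^2q^2\Lambda$. Take $q$ to be a sufficiently large constant times $m\log(m\Lambda/\eta)$. Then (\ref{assume}) holds for $\Lambda'$. By (\ref{flux2}), the exact evolution of a state in the range of $\Pi(\Lambda)$ stays within $2^{1-q}$ of the range of $\Pi(\Lambda')$. We may therefore concatenate $\lceil\beta\Lambda'|t|\rceil$ steps built for $\Lambda'$, reusing the ancillas, and their errors sum to less than $\eta$.

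We have shown that, for a block of $n$ links, $e^{-iH_{\cal P}t}$ can be applied with error $\eta$ on the range of $\Pi(\Lambda)$ using
\begin{equation}
(1+\Lambda|t|)\,{\rm poly}\big(n,\log(\Lambda/\eta)\big)
\label{blockcost}
\end{equation}
gates and ${\rm poly}(n,\log(\Lambda/\eta))$ qubits. The cost is linear in $\Lambda$, although the energies are of order $\Lambda^2$.

\section{\label{sec:whole}Evolving the whole lattice}

Divide the time $T$ into $O(1+\sqrt x\,T)$ slices of length at most $t_0$, and each slice into the layers of Sec.~\ref{sec:layers}. Take $\eta=2^{-k}$, where $k$ is a sufficiently large constant times ${\cal L}$. Blocks then have $O({\cal L}^d)$ links. Every error below is $\eta$ times a polynomial in $M$ and ${\cal L}$ per slice, so the total is at most $\epsilon$. The circuits are unitary, and it suffices to bound the error of each slice on the exact state at its beginning.

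\subsection{\label{sec:dense}States of finite energy density}

Let the initial state satisfy either hypothesis of (a). By (\ref{flux1}) or (\ref{flux2}), the exact state has $K\le C(wxM+k^2)$ at all times, up to an error $O(\eta)$. We apply (\ref{flux2}) once more for each of the at most $3^d$ layers of a slice. Each layer then only has to be correct on the range of $\Pi(\Lambda_{\max})$, where
\begin{equation}
\Lambda_{\max}^2=C(wxM+k^2).
\end{equation}

A single block might hold all of this energy, but using $\Lambda_{\max}$ in every block would cost $M^{3/2}$. We would like to give expensive circuits only to the blocks that need them. The difficulty is that the evolution changes $K_S$, so a record of $K_S$ could not be erased afterwards. We avoid it by applying differences of circuits.

Let $\Lambda_j=2^j\sqrt x$ for $j=0,\dots,j_*$, where $j_*=O({\cal L})$ is the first index with $\Lambda_{j_*}\ge\Lambda_{\max}$. For a block $S$, let ${\cal C}_j$ be the circuit (\ref{blockcost}) for the cutoff $\Lambda_j$. All ${\cal C}_j$ act on the same register, which includes the ancillas of the block. Since $|t|\le t_0$, the circuit ${\cal C}_j$ has $2^j{\cal L}^{O(1)}$ gates. We wish to apply to every block
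\begin{equation}
{\cal C}_{j_*}={\cal C}_0\,{\cal D}_1{\cal D}_2\cdots{\cal D}_{j_*},\qquad{\cal D}_j={\cal C}_{j-1}^\dagger{\cal C}_j .
\end{equation}
Let $Q_j=\Pi_S(\Lambda_{j-1})\otimes|0\rangle\langle0|$, and call the block {\it active at level $j$} if $Q_j=0$. All circuits with index at least $j-1$ approximate the same evolution on the range of $Q_j$. For $i,i'\ge j-1$ this gives
\begin{equation}
\|({\cal C}_i^\dagger{\cal C}_{i'}-1)Q_j\|\le2\eta,\qquad\|[{\cal C}_i^\dagger{\cal C}_{i'},Q_j]\|\le4\eta .
\label{quiet}
\end{equation}
Up to $O(\eta)$, therefore, ${\cal D}_j$ does nothing to an inactive block and leaves an active block active.

On the range of $\Pi(\Lambda_{\max})$ with clean ancillas, the number of blocks active at level $j$ is at most
\begin{equation}
n_j=\min\big(dM,\ \Lambda_{\max}^2/\Lambda_{j-1}^2\big).
\end{equation}
When ${\cal D}_j$ is due, each block has undergone ${\cal D}_{j+1}\cdots{\cal D}_{j_*}={\cal C}_j^\dagger{\cal C}_{j_*}$. By (\ref{quiet}), the bound $n_j$ still holds at that point, up to an error $O(M\eta)$.

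For each shape of block, we now proceed as follows.
\begin{enumerate}
\item Add $1-Q_j$ to a flag qubit for each block.
\item Sort the blocks by their flags, active blocks first. Use a sorting network with $O(M\log^2M)$ comparators \cite{Batcher}, and store the outcome of each comparison.
\item Apply ${\cal D}_j$, controlled on the flag, at those positions whose index is at most $n_j$.
\item Reverse the network. This erases the stored outcomes exactly, because the flags have not changed.
\item Repeat the first step.
\end{enumerate}
If at most $n_j$ blocks are active, this applies ${\cal D}_j$ to precisely the active blocks. By (\ref{quiet}), the last step clears the flags, and the result is within $O(M\eta)$ of applying ${\cal D}_j$ to every block. After the last level we apply ${\cal C}_0$ to all blocks.

We can now count the operations. Sorting and the circuits ${\cal C}_0$ take $M{\cal L}^{O(1)}$ gates per layer. The circuits ${\cal D}_j$ take $2^jn_j{\cal L}^{O(1)}$ gates. Bounding a minimum by the geometric mean,
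\begin{equation}
2^jn_j\le2^j\sqrt{dM}\,\frac{\Lambda_{\max}}{\Lambda_{j-1}}=2\sqrt{\frac{dM}{x}}\,\Lambda_{\max}\le C\sqrt w\,Mk .
\end{equation}
Summing over levels, shapes, layers and slices gives (\ref{main}).

Between layers, each link occupies only $O(\log\Lambda_{\max})=O({\cal L})$ qubits. If the blocks of a layer are treated in ${\cal L}^{O(1)}$ successive batches, they can share $O(M)+{\cal L}^{O(1)}$ ancillas. The bound $n_j$ holds for each batch, so the gate count keeps its form. This proves (a).

\subsection{\label{sec:low}Low-lying states}

Suppose that $H\le E_0+wx$. Applying (\ref{flux1}) to single links shows that, up to an error $O(M\eta)$, every link has $\sum_\alpha(E_l^\alpha)^2\le C(wx+k^2)$ at the beginning of every slice. By (\ref{flux2}), applied to each block, a layer increases such a bound by at most a constant times the number of links in a block. There are at most $3^d$ layers, so all blocks have $K_S\le wx{\cal L}^{O(1)}$ throughout the slice.

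We may therefore run the circuit (\ref{blockcost}) with $\Lambda=\sqrt{wx}\,{\cal L}^{O(1)}$ on all blocks in parallel, without sorting. Arrange the registers in the pattern of the lattice, as in Ref.~\cite{BY}. The qubits of a block then lie in a region of diameter ${\cal L}^{O(1)}$, and swaps reduce its gates to nearest-neighbor gates at the price of a factor ${\cal L}^{O(1)}$. Each layer has depth $\sqrt w\,{\cal L}^{O(1)}$, which proves (b).

\subsection{\label{sec:fermions}Including fermions}

In our units, staggered fermions with mass $O(1/a)$ add the terms
\begin{equation}
H_F=\sqrt x\sum_{l=(r,r')}\big(\kappa_l\,\chi_r^\dagger U_l\chi_{r'}+{\rm h.c.}\big)+\sqrt x\sum_r\mu_r\,\chi_r^\dagger\chi_r ,
\end{equation}
where $\kappa_l$ and $\mu_r$ are bounded and have period two. We add a constant to each term to make it nonnegative, and treat these terms in the same way as the plaquettes. Statement (a) continues to hold, as we now check.

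Sec.~\ref{sec:flux} is unchanged, since each new term has norm $O(x)$ and changes $\sqrt{K_S}$ by at most $b$. In Sec.~\ref{sec:cone}, take $B$ to be even in the fermion fields, and include the norms $\|[\chi_r(t),B]\|$ in $u_k$. The equation for $U_l$ is unchanged. The equations for ${\sf E}_l$ and $\chi_r$ acquire $\sqrt x$ times polynomials in nearby bounded fields. This adds $C\sqrt x\int_0^tu_{k-1}$ to the right side of (\ref{second}) and enlarges $c_0$. For $|t|\le1/\sqrt x$ we obtain $u_k\le2\|B\|(C\sqrt x|t|)^k/k!$, which is sufficient for Sec.~\ref{sec:layers}.

In Sec.~\ref{sec:block} we keep the same trajectories and add $R^\dagger H_FR/\Lambda$ to $W$. This is a polynomial of degree one in $\xi$, of size $O(m)$. Its coefficients are fermion bilinears, which commute with all $O_j$ and multiply the moments (\ref{moment}) by at most their norms. All estimates remain valid.

For each layer we use a Jordan--Wigner ordering in which the modes of a block are consecutive, so that its Hamiltonian acts only on its own qubits. A change of ordering is a permutation of qubits together with a sign for each inverted pair of occupied modes. To apply the signs, split the modes into two halves according to the new ordering. One pass in the old ordering, with a running parity of the second half, treats all pairs between the halves with $O(M)$ gates. Recursion within the halves gives $O(M\log M)$ gates (see also Ref.~\cite{Maskara}). The count (\ref{main}) is unaffected.

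\section{\label{sec:init}Initial States and Measurements}

The strong coupling vacuum has $K=0$ and is the state in which all registers are zero. It satisfies (a) with $w=1$, so a quench from it to any weak coupling is covered, including the preparation. The hypothesis holds with $w=O(1)$ for any state obtained from it by Wilson loop operators that use each link $O(\sqrt x)$ times. Statement (b) with $w=1$ covers all states with physical excitation energy up to $1/(g^2a)$. This includes the scattering of a fixed number of particles with energies below the lattice cutoff. We make no claim about the cost of preparing the interacting vacuum.

The circuit reproduces $e^{-iHT}$ with its overall phase, and can be controlled gate by gate. It can therefore be used for phase estimation, as proposed in Ref.~\cite{BY}. With $w=O(1)$, one run with physical energy resolution $\delta E\le1/a$ takes $M/(a\,\delta E)$ operations, up to logarithms, instead of $M/(ag^2\delta E)$. Electric energies are read directly from the registers. Wilson loops are polynomials in the link entries, and are measured after applying (F1) to the links of the loop.

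\section{\label{sec:conc}Summary and Conclusions}

We have shown that the U(1) and SU($N$) lattice gauge theories can be evolved with a number of operations proportional to the number of cells of the spacetime lattice, $Mt_{\rm phys}/a$, up to a polylogarithmic factor. The coupling, which multiplied the best earlier bounds by $1/g^2$, now appears only inside the logarithm. Although the method uses classical trajectories, it is not a semiclassical approximation. It converges to the exact evolution of the untruncated Hamiltonian for every $x\ge1$.

The size of the gain depends on how the parameters are scaled. In two spatial dimensions the continuum limit has $g^2\propto a$. For a fixed physical volume and time the cost then falls from $a^{-4}$ to $a^{-3}$, up to logarithms. In any dimension, the gain is a factor $1/g^2$ when $g$ is decreased on a given lattice. For SU($N$) in three spatial dimensions along the line of asymptotic freedom, $1/g^2$ is itself logarithmic in $1/a$, and we claim no improvement there.

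Several questions remain. The power of ${\cal L}$ in our bound is large, and we have not estimated the coupling at which the method would become preferable in practice. We have not tracked the dependence on $N$, and we have not proved a matching lower bound. At finite energy density our circuit uses long-range gates to sort the blocks. It would be interesting to know whether nearest-neighbor gates suffice in that case as well.

\appendix

\section{\label{app:reg}Functions of a Single Field Operator}

Here we prove the statement at the end of Sec.~\ref{sec:ops}.

If $O=E^\alpha_l$, a fixed group element conjugates $\tau^\alpha$ to a diagonal matrix. After applying this element by (F2), the eigenvalue of $O$ is a linear function of the labels. We compute it, apply the block encoding of $F$, and undo the computation and the rotation. This operation does not change $\lambda$.

If $O$ is the real or imaginary part of an entry of $U_l$, we apply (F1) and compute the value of $O$ at the grid point. We then apply the block encoding of $F$, and undo the computation and the transform. To bound the error, we use Jackson's theorem, whose proof by convolution also applies to operator-valued functions. It gives a polynomial $F_0$ of degree $2^{{\rm poly}(q)}$ with $\|F(u)-F_0(u)\|\le2^{-q}$ on $[-1,1]$. Suppose that $\phi$ and $F_0(O)\phi$ both lie below the cutoff of the transform. Multiplying the samples of $\phi$ by $F_0$ then gives exactly the samples of $F_0(O)\phi$. Sampling is an isometry, so the circuit produces $F(O)\phi$ with error $O(2^{-q})$.

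In a product of ${\rm poly}(q)$ elementary operators, the degrees of these polynomials sum to $2^{{\rm poly}(q)}$. A working cutoff $B=2^{{\rm poly}(q)}$ therefore contains all the intermediate vectors, up to the accumulated error. Since $\log B={\rm poly}(q)$, each factor costs ${\rm poly}(q)$ gates. The factors are contractions, so their errors add.

\section{\label{app:moments}Calculation of the Moment Bounds}

Here we prove (\ref{localize}) and (\ref{find}). We allow a separate scale $r_j\in[\rho,10]$ for each variable, replacing $r^{-p}$ in (\ref{moment}) by $(r_{j_1}\cdots r_{j_p})^{-1}$. We call $r_{j_1}\cdots r_{j_p}$ the weight of the monomial. Throughout, $|z|\le10$ and $k\le2q$. The vector $\phi$ is smooth, so that all moments are finite.

The functions $\sin v$ and $(\sin v)/v$ are Fourier transforms of measures of total variation one on $[-1,1]$. For $0\le p\le2q$ it follows that
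\begin{equation}
u^p\sigma(u)=\int_{|\theta|\le1/\Delta}e^{i\theta u}\,d\mu_p(\theta),\qquad\int|d\mu_p|\le\rho^p .
\label{fourier}
\end{equation}

We first show that a window preserves localization. By (\ref{alg}), for $|\theta|\le1/\Delta$ we have $e^{-i\theta O_j}Oe^{i\theta O_j}=(1+{\sf B})O$ with $\|{\sf B}\|\le C/(\Lambda\Delta)$. This conjugation replaces $\xi$ by $\xi+{\sf B}(\xi+z)$. It multiplies the weight of each factor of a monomial by at most
\begin{equation}
1+\frac{20\|{\sf B}\|}{\rho}\le1+\frac{C}{C_1^2q}.
\end{equation}
For large $C_1$, the $2q$th power of this number is at most two. Using (\ref{fourier}) with $p=0$, we obtain for every real $u$
\begin{equation}
\|e^{i\theta O_j}\phi\|^{(k)}_{z,r}\le2\|\phi\|^{(k)}_{z,r},\qquad\|\sigma(O_j-u)\phi\|^{(k)}_{z,r}\le2\|\phi\|^{(k)}_{z,r}.
\label{keep}
\end{equation}

We next show that a window centered at $z_j$ improves the scale of $\xi_j$. Let $r'$ be $r$ with $r_j$ replaced by $\rho$, and let $X=\|\sigma(\xi_j)\phi\|^{(k)}_{z,r'}$. In a monomial acting on $\sigma(\xi_j)\phi$, move all factors $\xi_j$ to the right. This takes at most $q^2$ exchanges of neighboring factors. By (\ref{alg}), each exchange produces shorter monomials, in which two factors of weight at least $\rho^2$ are replaced by terms of total weight at most $C/\Lambda$. Relative to the weight of the original monomial, all these corrections contribute at most
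\begin{equation}
\frac{Cq^2}{\Lambda\rho^2}\,X=\frac{C}{C_1^2}\,X\le\frac X2 .
\end{equation}
The reordered monomial ends in $\xi_j^p\sigma(\xi_j)\phi$. By (\ref{fourier}) and (\ref{keep}), it contributes at most $2\|\phi\|^{(k)}_{z,r}$. Therefore
\begin{equation}
\|\sigma(\xi_j)\phi\|^{(k)}_{z,r'}\le4\|\phi\|^{(k)}_{z,r}.
\end{equation}
Apply this with $z=y$ to the $m$ windows of $S_y$, starting with all scales equal to ten. Then apply (\ref{keep}) to the $m$ windows of $S_y^\dagger$. Since ${\cal N}\ge1$, we obtain (\ref{localize}).

For (\ref{find}), the bound $\sigma(u)\le(\rho/|u|)^{2q}$ gives
\begin{equation}
\sum_{y\in\Delta\mathbb{Z},\ |u-y|\ge2\rho}\sigma(u-y)^2\le2\sum_{p\ge0}\Big(2+\frac{p}{2q}\Big)^{-4q}\le6\cdot2^{-4q}\le2^{-2q}.
\label{tail}
\end{equation}
Because $J$ is an isometry, $\|[1-P(Y)]\phi\|^2\le\sum_{y\notin Y}\|S_y\phi\|^2$. Classify the labels by the first coordinate $j$ for which $|y_j-z_j|>4r$. The sums over the later coordinates give the identity. There are at most $(8r/\Delta+1)^m\le\Lambda^m$ choices for the earlier coordinates. By (\ref{keep}), each choice produces a vector $\phi'$ with $\|\phi'\|^{(q)}_{z,r}\le2^m\|\phi\|^{(q)}_{z,r}$. The sum over $y_j$ equals $\|f(\xi_j)\phi'\|^2$, where
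\begin{equation}
f(u)^2=\frac1{\cal N}\sum_{|y_j-z_j|>4r}\sigma(u+z_j-y_j)^2 .
\end{equation}
We have $f\le1$ everywhere, and $f\le2^{-q}$ for $|u|\le2r$ by (\ref{tail}). Thus $f(u)\le2^{-q}+|u/2r|^q$, and
\begin{equation}
\|f(\xi_j)\phi'\|\le2^{1-q}\|\phi'\|^{(q)}_{z,r}.
\end{equation}
Summing the squares over $j$ and over the earlier coordinates proves (\ref{find}).

\end{document}
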